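# Counting the closed ideals of operators on C(K) and other classical non-reflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be an infinite compact metric space. We prove that the algebra of operators on $C(K)$ has exactly $2^{\mathfrak c}$ closed ideals unless $C(K)$ is isomorphic to $c_0$. We obtain the same count for $\ell_1\oplus c_0$, $(\bigoplus\ell_1^n)_{c_0}$ and $(\bigoplus\ell_\infty^n)_{\ell_1}$. This solves a problem of Laustsen, Odell, Schlumprecht and Zsák. We also construct $2^{\mathfrak c}$ closed ideals of strictly singular operators on each of $L_1[0,1]$, $C[0,1]$ and $\ell_\infty$.

## 1. Introduction

Scalars are real or complex, and $\mathfrak c=2^{\aleph_0}$. We write $\mathcal L(X)$ for the algebra of bounded operators on $X$. Ideals are two-sided. An ideal is *small* if it consists of strictly singular operators, and *large* otherwise. If $X$ is separable, then $|\mathcal L(X)|\le\mathfrak c$, so there are at most $2^{\mathfrak c}$ ideals.

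### Previous results

Johnson and Schechtman [JS] proved that $\mathcal L(L_p)$ has $2^{\mathfrak c}$ closed ideals for $1<p\ne2<\infty$. Freeman, Schlumprecht and Zsák [FSZ] proved the same for $\ell_p\oplus\ell_q$ with $1\le p<q<\infty$, and for $\ell_p\oplus c_0$ with $1<p<\infty$. Much less was known for the following spaces.

- **$C[0,1]$ and $\ell_\infty$.** Johnson, Pisier and Schechtman [JPS] constructed $\mathfrak c$ closed ideals.
- **$C(K)$ with $K$ countable.** To our knowledge, only finitely many closed ideals were known on $C[0,\omega^\omega]$. Kania and Laustsen [KL] describe the classification for countable $K$, beyond the case of $c_0$, as appearing intractable.
- **$\ell_1\oplus c_0$.** Sirotkin and Wallis [SW] constructed $\aleph_1$ closed ideals. This is recorded as the best known bound in [AL].
- **$(\bigoplus\ell_1^n)_{c_0}$.** Four closed ideals were known. Laustsen, Odell, Schlumprecht and Zsák [LOSZ] asked whether the closure of the operators factoring through $c_0$ is the maximal ideal, in which case there would be no others. Leung [Le] identified the unique maximal ideal for the dual space.
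- **$L_1$.** The paper [JPS] constructs $\mathfrak c$ small closed ideals and asks whether there are more than $\mathfrak c$ closed ideals. Nasseri [N] recently found a fourth proper large closed ideal. He also reports that Acuaviva has announced $2^{\mathfrak c}$ closed ideals, with details deferred, using constructions related to complemented subspaces of $L_1$.

We know Acuaviva's announcement only through [N], and we claim no priority for the total count on $L_1$. As reported there, it makes no assertion about small ideals or about the other spaces above.

### New results

Let $K^{(\omega)}$ denote the $\omega$-th Cantor–Bendixson derivative of $K$.

**Theorem A.** *If $K$ is a compact metric space with $K^{(\omega)}\neq\emptyset$, then $\mathcal L(C(K))$ has exactly $2^{\mathfrak c}$ closed ideals, and $2^{\mathfrak c}$ of them are large. In particular this holds for $C[0,1]$ and $C[0,\omega^\omega]$.*

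For every other infinite compact metric space, $C(K)\cong c_0$ [BP], and there are exactly three closed ideals [GMF]. Theorem A therefore determines the number of closed ideals for all separable $C(K)$ spaces.

**Theorem B.** *If $X$ is $\ell_1\oplus c_0$, $(\bigoplus\ell_1^n)_{c_0}$ or $(\bigoplus\ell_\infty^n)_{\ell_1}$, then $\mathcal L(X)$ has exactly $2^{\mathfrak c}$ closed ideals.*

In particular, the question of [LOSZ] has a negative answer.

**Theorem C.** *Each of $\mathcal L(L_1[0,1])$ and $\mathcal L(C[0,1])$ has exactly $2^{\mathfrak c}$ small closed ideals. The algebra $\mathcal L(\ell_\infty)$ has at least $2^{\mathfrak c}$ small closed ideals.*

We do not determine the exact number for $\ell_\infty$.

### Method

Gasparis and Leung [GL] found continuum many incomparable complemented subspaces of each Schreier space of finite order. Their argument rests on the Schreier condition: a configuration that is small compared with its position behaves trivially, while a large one does not. They replace an arbitrary operator by a map between index sets [GL, Proposition 3.13], and a count rules out such maps between mismatched scales. Their results were applied to ideals on Schreier spaces in [BKL].

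A similar condition appears in our constructions, on an *operator* instead of on the norm. Each of our operators is a sum of blocks. The $m$-th block behaves trivially on every configuration no larger than the earlier blocks, but not on configurations of its own size. The $n$-th block then cannot be recovered from the earlier blocks, which are too small, or from the later ones, which look trivial at scale $n$.

The estimate in Section 3 resembles the averaging estimate of [GL, Lemma 2.3]. Sections 4 and 6, like [GL], pass from operators to maps of index sets.

## 2. A criterion

The following is a seminorm version of the almost disjoint family argument of [JS] and [FSZ].

**Lemma 1.** *Let $R_M\in\mathcal L(Y,Z)$ for $M\subseteq\mathbb N$. Suppose there are $c>0$ and seminorms $p_n$ on $\mathcal L(Y,Z)$ such that:*

*(a) $p_n(S)\le\|S\|$ for all $S$;*

*(b) $p_n(R_M)\ge c$ whenever $n\in M$;*

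*(c) for all $M$, $A\in\mathcal L(Z)$ and $B\in\mathcal L(Y)$, we have $p_n(AR_MB)\to0$ as $n\to\infty$ with $n\notin M$.*

*If each of $Y$ and $Z$ is isomorphic to a complemented subspace of $X$, then $\mathcal L(X)$ has at least $2^{\mathfrak c}$ closed ideals. They are generated by copies of operators $R_M$ with $M$ infinite.*

*Proof.* Choose $U:X\to Y$, $U':Y\to X$, $V:Z\to X$ and $V':X\to Z$ with $UU'=I_Y$ and $V'V=I_Z$. Let $\mathcal C$ be a family of $\mathfrak c$ infinite subsets of $\mathbb N$ with pairwise finite intersections. For $\mathcal A\subseteq\mathcal C$, let $\mathcal I_{\mathcal A}$ be the closed ideal generated by $\{VR_MU:M\in\mathcal A\}$.

For $L\in\mathcal C$, the formula
$$q_L(S)=\limsup_{n\in L}p_n(V'SU')$$
defines a continuous seminorm on $\mathcal L(X)$. By (b), $q_L(VR_LU)\ge c$. By (c), $q_L(CVR_MUD)=0$ whenever $M\in\mathcal C\setminus\{L\}$ and $C,D\in\mathcal L(X)$. Hence $VR_LU\in\mathcal I_{\mathcal A}$ if and only if $L\in\mathcal A$. ∎

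## 3. Proof of Theorem A

### The operators

Let $\mathcal F_l$ be the family of subsets of $\mathbb N$ with at most $l$ elements. It is a countable compact subset of $\{0,1\}^{\mathbb N}$, and its $l$-th derivative is $\{\emptyset\}$. Define
$$l_0=1,\qquad a_n=nl_{n-1},\qquad b_n=l_{n-1},\qquad l_n=a_nb_n,$$
and put
$$Y=\Big(\bigoplus_n C(\mathcal F_{a_n})\Big)_{c_0},\qquad Z=\Big(\bigoplus_n C(\mathcal F_{l_n})\Big)_{c_0}.$$

The one-point compactifications of $\bigsqcup\mathcal F_{a_n}$ and $\bigsqcup\mathcal F_{l_n}$ have a single point as their $\omega$-th derivative. By the Mazurkiewicz–Sierpiński theorem, both are homeomorphic to $[0,\omega^\omega]$. So $Y$ and $Z$ are isomorphic to hyperplanes of $C[0,\omega^\omega]$.

If $K^{(\omega)}\ne\emptyset$, then $K$ contains a copy of $[0,\omega^\omega]$. This follows from the same theorem if $K$ is countable, and otherwise $K$ contains a Cantor set. By the Borsuk–Dugundji extension theorem, $C(K)$ contains complemented copies of $Y$ and $Z$.

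Cut each $x=\{x_1<\dots<x_r\}\in\mathcal F_{l_n}$ into $b_n$ consecutive, possibly empty, *windows*
$$W_kx=\{x_j:(k-1)a_n<j\le ka_n\}\in\mathcal F_{a_n},\qquad 1\le k\le b_n.$$
Each $W_k$ is continuous, because $(W_kx)\cap[1,q]$ depends only on $x\cap[1,q]$. Define a contraction
$$T_n:C(\mathcal F_{a_n})\to C(\mathcal F_{l_n}),\qquad T_nf(x)=\frac1{b_n}\sum_{k=1}^{b_n}f(W_kx).$$
Let $R_M:Y\to Z$ be diagonal, with $n$-th block $T_n$ if $n\in M$ and $0$ otherwise.

Suppose that $x'$ is an initial segment of $x\in\mathcal F_{l_m}$, and let $r=|x\setminus x'|$. At most $r/a_m+2$ windows of $x$ differ from the corresponding windows of $x'$. Combining this with $\|T_m\|\le1$ gives
$$|T_mf(x)-T_mf(x')|\le\min\Big\{2r,\ \frac{2r}{l_m}+\frac4{b_m}\Big\}\qquad(\|f\|\le1).\tag{1}$$

### The seminorms

Fix $n$. For nonempty $s\in\mathcal F_{l_n}$, let $s^*$ be its last nonempty window. Let $f_s\in C(\mathcal F_{a_n})\subset Y$ be the indicator of the clopen set
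$$\{x\in\mathcal F_{a_n}: s^*\text{ is an initial segment of }x\}.$$
For fixed $s$ with $0\le|s|<l_n$, the functions $f_{s\cup\{i\}}$, where $i$ lies beyond $s$, have disjoint supports. Hence they tend weakly to $0$ as $i\to\infty$.

For $t=\{t_1<\dots<t_{l_n}\}$, write $t|j=\{t_1,\dots,t_j\}$ and put
$$g_t=\frac1{a_n}\sum_{j=1}^{l_n}f_{t|j}.$$
If $f_{t|j}(x)=1$, then $\min x$ is the least element of the window of $t$ containing $t_j$. So at most $a_n$ summands are nonzero at any point, and exactly $a_n$ are nonzero at each $W_kt$. Thus
$$\|g_t\|=1,\qquad T_ng_t(t)=1.\tag{2}$$

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and define
$$p_n(S)=\lim_{t_1,\mathcal U}\cdots\lim_{t_{l_n},\mathcal U}\|Sg_t\|.$$
By (2), conditions (a) and (b) hold with $c=1$. Since $p_n(AS)\le\|A\|p_n(S)$, condition (c) follows from the next lemma. Its estimate is a finite-depth analogue of having summable Szlenk index, in the sense of [GKL].

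**Lemma 2.** *If $n\notin M$ and $B\in\mathcal L(Y)$ has norm at most $1$, then $p_n(R_MB)\le7/n$.*

*Proof.* For $q\ge0$, define a finite rank contraction $P_q$ on $Z$ by
$$(P_qz)_m(x)=\begin{cases}z_m(x\cap[1,q])&\text{if }m\le q,\\0&\text{if }m>q.\end{cases}$$
By uniform continuity of the components, $P_qz\to z$ for every $z\in Z$.

Put $z_s=R_MBf_s$, and fix $\theta<p_n(R_MB)$ and $\varepsilon>0$. Starting from $q_0=0$, choose increasing sequences $(t_j)$ and $(q_j)$, for $1\le j\le l_n$, as follows.

First choose $t_j$ so that $\|P_{q_{j-1}}z_{t|j}\|<\varepsilon$ and so that, with $t_1,\dots,t_j$ fixed, the remaining iterated limit of $\|R_MBg_t\|$ still exceeds $\theta$. The first requirement holds for all large $t_j$, by weak nullity. The second holds on a set in $\mathcal U$. Then choose $q_j$ with $\|z_{t|j}-P_{q_j}z_{t|j}\|<\varepsilon$.

For the resulting $t$,
$$a_n\theta<\Big\|\sum_jz_{t|j}\Big\|\le\|h\|+2l_n\varepsilon,\qquad\text{where }h=\sum_{j=1}^{l_n}(P_{q_j}-P_{q_{j-1}})z_{t|j}.$$

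We have $h_m=0$ for $m\notin M$. Let $m\in M$ and $x\in\mathcal F_{l_m}$, and put $r_j=|x\cap(q_{j-1},q_j]|$. Then $\sum_jr_j\le l_m$. The $j$-th summand of $h_m(x)$ is of one of three kinds.

- If $q_j<m$, it vanishes.
- If $q_{j-1}<m\le q_j$, it has modulus at most $1$. This happens for at most one $j$.
- If $m\le q_{j-1}$, it equals $T_mf(x\cap[1,q_j])-T_mf(x\cap[1,q_{j-1}])$ for some $f$ with $\|f\|\le1$. So (1) applies with $r=r_j$.

For $m<n$, the first bound in (1) gives $|h_m(x)|\le1+2l_{n-1}$. For $m>n$ we have $b_m\ge l_n$, and the second bound gives
$$|h_m(x)|\le1+2+4l_n/b_m\le7.$$
Thus $\|h\|\le7l_{n-1}=7a_n/n$. Letting $\varepsilon\to0$ gives $\theta\le7/n$. ∎

Lemma 1 now gives $2^{\mathfrak c}$ closed ideals. If $M$ is infinite, choose one vector $g_t$ in each block $n\in M$. By (2), $R_M$ is an isometry on the closed span of these vectors. So the nonzero ideals obtained are large. This proves Theorem A. ∎

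## 4. Proof of Theorem B for $\ell_1\oplus c_0$

There are finite regular graphs whose degree and girth are both arbitrarily large [ES]. Every graph has a bipartite subgraph containing at least half of its edges. We can therefore choose disjoint finite bipartite graphs $G_n$, with vertex classes $I_n,J_n$, with $h_n$ vertices and $e_n$ edges, such that
$$\operatorname{girth}G_n>h_1+\dots+h_{n-1},\qquad(2+e_1+\dots+e_{n-1})\sqrt{h_n/e_n}\le1/n.\tag{3}$$

There are signs $\sigma_{ij}$ on the edges such that
$$\Big|\sum_{ij\in G_n}\sigma_{ij}x_iy_j\Big|\le8\sqrt{h_ne_n}\qquad\text{whenever }|x_i|,|y_j|\le1.\tag{4}$$
Indeed, take the signs at random. For fixed $x_i,y_j\in\{\pm1\}$, Hoeffding's inequality shows that the left side exceeds $2\sqrt{h_ne_n}$ with probability at most $2\exp(-2h_n)$. Take a union bound over the $2^{h_n}$ choices. Convexity and splitting into real and imaginary parts then give (4).

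Let $I=\bigcup I_n$ and $J=\bigcup J_n$. Define a contraction $R_M:\ell_1(J)\to c_0(I)$ by its matrix: $R_M(i,j)=\sigma_{ij}$ if $ij$ is an edge of some $G_m$ with $m\in M$, and $R_M(i,j)=0$ otherwise. Writing $u_j$ for the unit vectors, put
$$p_n(S)=\frac1{e_n}\Big|\sum_{ij\in G_n}\sigma_{ij}(Su_j)(i)\Big|.$$
Conditions (a) and (b) hold with $c=1$.

To check (c), let $n\notin M$ and let $A,B$ be contractions. Then
$$(AR_MBu_j)(i)=\langle A^*u_i,R_MBu_j\rangle,$$
and the vectors $A^*u_i$ and $Bu_j$ lie in unit balls of $\ell_1$ spaces. The expression for $p_n$ is continuous and convex in each of these vectors separately. It is therefore bounded by its supremum over unimodular multiples of unit vectors:
$$p_n(AR_MB)\le\sup\frac1{e_n}\Big|\sum_{ij\in G_n}\sigma_{ij}x_iy_jR_M(\psi(i),\psi(j))\Big|.\tag{5}$$
Here $|x_i|=|y_j|=1$, and $\psi$ maps $I_n$ into $I$ and $J_n$ into $J$.

Fix $\psi$ and let $W$ be its range, so that $|W|\le h_n$. Let $\mathcal K$ be the convex hull of the matrices $(\alpha_i\beta_j)$ on $(W\cap I)\times(W\cap J)$ with $|\alpha_i|,|\beta_j|\le1$. We claim that
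$$R_M|_W\in(2+e_1+\dots+e_{n-1})\mathcal K.$$

Each edge of a graph $G_m$ with $m<n$ contributes one element of $\mathcal K$. By (3), the edges of the graphs $G_m$, $m>n$, that lie within $W$ form a forest. Root each of its components, and split the edges into two classes according to whether the child lies in $I$ or in $J$.

The first class gives a matrix with at most one nonzero entry $\tau_i$ in each row $i$, say in column $\rho(i)$. If $(\xi_j)$ are independent random signs, this matrix is the expectation of $(\tau_i\xi_{\rho(i)}\xi_j)_{i,j}$, so it belongs to $\mathcal K$. The second class is symmetric. This proves the claim.

The claim and (3)–(5) give $p_n(AR_MB)\le8/n$. Lemma 1 applies to $X=\ell_1\oplus c_0$. ∎

## 5. Proof of Theorem B for $(\bigoplus\ell_1^n)_{c_0}$ and its dual

Let $\pi_2$ denote the $2$-summing norm. We use two classical theorems [DJT, Chapters 2 and 3].

- **Grothendieck.** There is a constant $\kappa$ such that $\pi_2(S)\le\kappa\|S\|$ whenever $S$ maps $\ell_1^m$ into a Hilbert space, or maps a $C(K)$ space into an $L_1$ space.
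- **Pietsch.** A $2$-summing operator $S$ factors through a $C(K)$ space, with factors of norms at most $1$ and $\pi_2(S)$.

**Lemma 3.** *For every $N\in\mathbb N$ and $\delta>0$ there are a space $E=\ell_\infty^k(\ell_1^m)$, an operator $T:E\to\ell_2^d$ and vectors $x_1,\dots,x_d$ in the unit ball of $E$ such that:*

*(i) $\|T\|\le3$, and $\pi_2(T|_F)\le3\kappa$ for every subspace $F$ with $\dim F\le N$;*

*(ii) $(Tx_s)(s)\ge1/2$ for every $s$;*

*(iii) $\sum_s|x^*(x_s)|^2\le\delta^2d$ whenever $\|x^*\|\le1$.*

*Proof.* Let $g_{js}$, for $j\le m$ and $s\le d$, be independent real standard Gaussian variables. Put
$$\tau=\sqrt{\log m},\qquad D_s=\{j:|g_{js}|>\tau\}.$$
Define random vectors $z_s$ in the unit ball of $\ell_1^m$ by $z_s(j)=\operatorname{sign}(g_{js})/|D_s|$ for $j\in D_s$, and $z_s(j)=0$ otherwise.

The variable $|D_s|$ is binomial, with mean of order $\sqrt{m/\log m}$. So it tends to infinity in probability as $m\to\infty$. Fix $m$ so large that
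$$\log m\ge2N,\qquad\mathbb P(D_s\ne\emptyset)\ge3/4,\qquad\mathbb E\|z_s\|_2^2\le\delta^2/2.$$
By symmetry, $\mathbb E z_s(j)z_s(j')=0$ for $j\ne j'$. Hence $\mathbb E|\langle z_s,y\rangle|^2\le\delta^2/2$ whenever $\|y\|_\infty\le1$.

Let $\Omega_0$ be the event that each of the $m^2$ averages $d^{-1}\sum_sz_s(j)z_s(j')$ is within $\delta^2/(2m^2)$ of its mean. By the law of large numbers, we may fix $d$ with $\mathbb P(\Omega_0)\ge3/4$. Put $x_s=1_{\Omega_0}z_s$. Then at every sample point $\omega$,
$$\sum_s|\langle x_s(\omega),y\rangle|^2\le\delta^2d\qquad(\|y\|_\infty\le1).\tag{6}$$

The vectors $z_1,\dots,z_d$ generate a finite $\sigma$-algebra. Let $E$ be the space of $\ell_1^m$-valued functions measurable for it, with the supremum norm. Then $E=\ell_\infty^k(\ell_1^m)$ for some $k$. Its dual ball is the convex hull of the functionals $x\mapsto\langle x(\omega),y\rangle$ with $\|y\|_\infty\le1$. So (6) gives (iii).

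With $g_j=(g_{js})_{s\le d}$, define
$$Tx=\frac1\tau\,\mathbb E\sum_{j=1}^mx(j)g_j.$$
Then $(Tx_s)(s)\ge\mathbb P(\Omega_0\cap\{D_s\ne\emptyset\})\ge1/2$, which is (ii).

Let $\dim F\le N$. There is an orthogonal projection $P$, with real matrix and rank $r\le2N$, such that $PT=T$ on $F$. Since $\mathbb E\exp(\|Pg_j\|^2/4)=2^{r/2}$, Jensen's inequality gives
$$\mathbb E\max_j\|Pg_j\|^2\le4\log(m2^{r/2})\le9\tau^2.$$
Let $Q_\omega:\ell_1^m\to\ell_2^d$ have columns $Pg_j(\omega)/\tau$. Then $\mathbb E\|Q_\omega\|\le3$, and $PT$ is the expectation of the operators $x\mapsto Q_\omega x(\omega)$. So $\|PT\|\le3$ and, by Grothendieck's theorem, $\pi_2(PT)\le3\kappa$. Taking $\dim F=1$ also shows that $\|T\|\le3$. ∎

Choose $T_n:E_n\to\ell_2^{d_n}$ and $(x_s^n)$ recursively, by applying Lemma 3 with
$$N=1+\sum_{m<n}\dim E_m,\qquad\delta=\frac1{n\Gamma_n},\qquad\Gamma_n=\max\{3\kappa,\pi_2(T_1),\dots,\pi_2(T_{n-1})\}.$$
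Let $F_n=L_1(\{\pm1\}^{d_n})$, and let $i_n:\ell_2^{d_n}\to F_n$ be the contraction that sends the unit vectors to the Rademacher functions. Put
$$Y=\Big(\bigoplus E_n\Big)_{c_0},\qquad Z=\Big(\bigoplus F_n\Big)_{c_0}.$$
Both are $c_0$-sums of finite-dimensional $\ell_1$ spaces, so both embed complementably in $(\bigoplus\ell_1^n)_{c_0}$. Let $R_M:Y\to Z$ be diagonal, with $n$-th block $i_nT_n$ if $n\in M$ and $0$ otherwise.

For $S:E_n\to F_n$, put $\varphi_n(S)=d_n^{-1}\sum_s\|Sx_s^n\|$. By (ii) and (iii),
$$\varphi_n(S)\le\|S\|,\qquad\varphi_n(i_nT_n)\ge\tfrac12,\qquad\varphi_n(S)\le\frac{\pi_2(S)}{n\Gamma_n}.\tag{7}$$

Let $M$ be a *finite* set with $n\notin M$, and consider contractions
$$B=(B_m):E_n\to\Big(\bigoplus_{m\in M}E_m\Big)_\infty,\qquad A:\Big(\bigoplus_{m\in M}F_m\Big)_\infty\to F_n.$$
We have $\pi_2(i_mT_mB_m)\le\Gamma_n$ for each $m\in M$. For $m<n$ this follows from the definition of $\Gamma_n$, and for $m>n$ from (i).

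Factor each $i_mT_mB_m$ by Pietsch's theorem. A finite $\ell_\infty$-sum of $C(K)$ spaces is a $C(K)$ space. So $A(\bigoplus i_mT_m)B$ factors through a $C(K)$ space, with factors of norms at most $1$ and $\Gamma_n$. Its target is an $L_1$ space, so its $2$-summing norm is at most $\kappa\Gamma_n$. By (7),
$$\varphi_n\Big(A\Big(\bigoplus_{m\in M}i_mT_m\Big)B\Big)\le\frac\kappa n.\tag{8}$$

For $S\in\mathcal L(Y,Z)$, put $p_n(S)=\varphi_n(S_{nn})$, where $S_{nn}$ is the $n$-th diagonal block. Conditions (a) and (b) follow from (7). For arbitrary $M$, the operators $R_{M\cap[1,q]}$ converge strongly to $R_M$ as $q\to\infty$, and $E_n$ is finite-dimensional. Hence (8) gives
$$p_n(AR_MB)\le\kappa\|A\|\|B\|/n\qquad(n\notin M).$$
Lemma 1 applies to $(\bigoplus\ell_1^n)_{c_0}$.

For the dual space, use $R_M^*:Z^*\to Y^*$ and the seminorms $S\mapsto\varphi_n((S_{nn})^*)$. Again (a) and (b) follow from (7). Let $A\in\mathcal L(Y^*)$ and $B\in\mathcal L(Z^*)$ be contractions. For finite $M$, the block $(AR_M^*B)_{nn}$ is a composition of maps between finite-dimensional spaces, and its adjoint has the form in (8). Since $Z^*$ is an $\ell_1$-sum, $R_{M\cap[1,q]}^*\to R_M^*$ strongly for every $M$. So (c) holds, and Lemma 1 applies to $(\bigoplus\ell_\infty^n)_{\ell_1}$. This completes the proof of Theorem B. ∎

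## 6. Proof of Theorem C

The two counting estimates in Lemma 4 are adapted from [JPS], where the whole system of functions satisfies a $\Lambda(p)$ inequality. The new point is to require that inequality only on sets satisfying a Schreier condition.

Put $d_0=2$. Recursively, set $\eta_n=d_{n-1}^{-2}$ and choose $d_n\ge(d_0+\dots+d_{n-1})^2$, together with a set $V_n$ of $d_n$ functions $\{1,\dots,d_n\}\to\{\pm1\}$. We require that every product of between one and four distinct members of $V_n$ has mean at most $\eta_n$ in modulus. Independent random signs achieve this for large $d_n$, since the probability of failure is at most $2d_n^4\exp(-\eta_n^2d_n/2)$.

Let $\Delta=\prod_n\{1,\dots,d_n\}$, with the product $\mu$ of the uniform measures. Regard the members of $V_n$ as functions of the $n$-th coordinate. Put $V=\bigcup V_n$ and $\langle f,g\rangle=\int fg\,d\mu$.

We claim that
$$\Big\|\sum_{v\in F}\varepsilon_vv\Big\|_4\le\sqrt{2|F|}\qquad\text{if }F\subset\bigcup_{m\ge n}V_m,\quad|F|\le d_{n-1},\quad|\varepsilon_v|\le1.\tag{9}$$
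Expand the fourth power. At most $3|F|^2$ quadruples split into equal pairs. By independence of the coordinates, every other quadruple contributes at most $\eta_n$ in modulus. The total is at most $3|F|^2+\eta_n|F|^4\le4|F|^2$, which proves (9).

**Lemma 4.** *For every $A\in\mathcal L(L_1(\mu))$,*
$$\frac1{d_n}\sum_{v\in V_n}\ \sup_{w\in V\setminus V_n}|\langle Aw,v\rangle|\longrightarrow0.$$

*Proof.* Fix $\gamma>0$, and let $H_n$ be the set of $v\in V_n$ for which the supremum exceeds $\gamma$. Choose a map $\psi:H_n\to V\setminus V_n$ with $|\langle A\psi(v),v\rangle|>\gamma$. The average in the statement is at most $\gamma+\|A\||H_n|/d_n$. So it suffices to prove $|H_n|=O(\sqrt{d_n})$.

*The fibres of $\psi$ are bounded.* Every operator on $L_1$ is a linear combination of positive operators. Hence there is $g\in L_1$ with $|Aw|\le g$ for all $w\in V$. Choose $C$ with $\int_{\{g>C\}}g\le\gamma/2$.

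Let $F\subset\psi^{-1}(w)$ with $|F|\le d_{n-1}$. For suitable unimodular $\varepsilon_v$, inequality (9) gives
$$\gamma|F|\le\int g\,\Big|\sum_{v\in F}\varepsilon_vv\Big|\le C\sqrt{2|F|}+\frac\gamma2|F|.$$
Thus $|F|\le8C^2/\gamma^2$. Once $d_{n-1}>8C^2/\gamma^2$, this bound therefore holds for every whole fibre.

*The range of $\psi$ is small.* At most $\sqrt{d_n}$ of its points lie in $\bigcup_{m<n}V_m$. Let $F$ be the rest of the range. Then $F\subset\bigcup_{m>n}V_m$ and $|F|\le d_n$, so (9) applies to $F$.

For $j\le d_n$, let $g_j=A^*1_{\{\omega_n=j\}}$. Then $\sum_j|g_j|\le\|A\|$ almost everywhere, because $\|\sum_j\varepsilon_jg_j\|_\infty\le\|A\|$ for all unimodular $\varepsilon_j$. If $w=\psi(v)$, then
$$\gamma<|\langle Aw,v\rangle|\le\sum_j|\langle w,g_j\rangle|.$$
Sum over $w\in F$, and use (9) and Hölder's inequality:
$$\gamma|F|\le\sqrt{2|F|}\sum_j\|g_j\|_{4/3}\le\sqrt{2|F|}\,d_n^{1/4}\Big(\int\sum_j|g_j|^{4/3}\Big)^{3/4}\le\sqrt{2|F|}\,d_n^{1/4}\|A\|.$$
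So $|F|\le2\gamma^{-2}\|A\|^2\sqrt{d_n}$. Together with the bound on the fibres, this gives $|H_n|=O(\sqrt{d_n})$. ∎

**The space $L_1$.** Put $V_M=\bigcup_{m\in M}V_m$. Define $J_M:\ell_1(V)\to L_1(\mu)$ by $J_Mu_v=v$ for $v\in V_M$, and $J_Mu_v=0$ otherwise. Let
$$p_n(S)=\frac1{d_n}\sum_{v\in V_n}|\langle Su_v,v\rangle|.$$
Conditions (a) and (b) hold with $c=1$. For $n\notin M$ and $v\in V_n$,
$$|\langle AJ_MBu_v,v\rangle|\le\|B\|\sup_{w\in V\setminus V_n}|\langle Aw,v\rangle|,$$
so Lemma 4 gives (c). Lemma 1 applies to $L_1[0,1]\cong L_1(\mu)$.

**The spaces $C[0,1]$ and $\ell_\infty$.** Let $(Y,Z)$ be either $(C(\Delta),c_0(V))$ or $(L_\infty(\mu),\ell_\infty(V))$. In the first case both spaces embed complementably in $C[0,1]$. In the second, both are isomorphic to $\ell_\infty$ [AK].

Define $D_M:Y\to Z$ by
$$(D_Mf)(v)=1_{V_M}(v)\langle f,v\rangle.$$
Its values lie in $c_0(V)$. For $f$ depending on finitely many coordinates this follows from $\eta_n\to0$, and for general $f$ it follows by approximation in $L_1$.

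Let $\iota:L_1(\mu)\to Y^*$ and $\lambda:\ell_1(V)\to Z^*$ be the canonical embeddings. Let $r:Z^*\to\ell_1(V)$ be restriction to $c_0(V)$. Let $Q:Y^*\to L_1(\mu)$ restrict a functional to $C(\Delta)$ and take the density of the absolutely continuous part of the resulting measure. These four maps are contractions, and
$$Q\iota=I,\qquad r\lambda=I,\qquad D_M^*=\iota J_Mr.$$
Consequently,
$$QD_M^*\lambda=J_M,\qquad Q(AD_MB)^*\lambda=(QB^*\iota)\,J_M\,(rA^*\lambda).$$
So the seminorms $S\mapsto p_n(QS^*\lambda)$ satisfy (a)–(c) for the family $(D_M)$, and Lemma 1 applies.

**Smallness.** Each $J_M$ factors through $L_2(\mu)$, so it is weakly compact. Hence $D_M^*$ and $D_M$ are weakly compact too. Weakly compact operators on $L_1$, $C[0,1]$ and $\ell_\infty$ are strictly singular, by the Dunford–Pettis property [AK]. All the ideals constructed in this section are therefore small. This proves Theorem C. ∎
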